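\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\R{\mathbb R}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\K{\mathcal K}
\def\D{\mathcal D}

\title{Velocity, fluctuations and large deviations of the $L$-branching Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $L$-BBM is a branching Brownian motion in which a particle is removed as soon as it falls a distance $L$ behind the rightmost one. The theory of noisy fronts of Brunet, Derrida, Mueller and Munier predicts the statistics of its position for large $L$. Only the leading correction to the velocity had been proved. We obtain the velocity up to $o(L^{-3})$, including the predicted term in $\ln L/L^3$, and we show that the position converges to a L\'evy process on the time scale $L^3$. We also find the large deviation function on the scale $L^{-3}$ around the typical velocity, the long time limit being taken first. It agrees with the prediction above an explicit threshold. Below the threshold the prediction fails and the function is linear, for every initial condition.
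\end{abstract}

\section{Introduction}

In a branching Brownian motion (BBM), particles diffuse independently on the line and each of them splits into two at rate $1$. We take the variance of the motion to be $2t$; other values are recovered by rescaling space. The rightmost particle then has velocity $2$. The probability that it has another velocity $v$ during a long time $t$ decays as $\exp[-t\,\psi_{\rm BBM}(v)]$, where \cite{CR,DS2}
\begin{equation}\label{psiBBM}
\psi_{\rm BBM}(v)=\begin{cases} v^2/4-1 & \text{for } v\ge 2,\\ \gamma\,(2-v) & \text{for } -2\gamma\le v\le 2,\end{cases}
\qquad\qquad \gamma=\sqrt2-1 .
\end{equation}

Selection changes this picture. When it limits the population to about $N$ particles, the phenomenological theory of \cite{BD,BDMM} predicts that the velocity, and for $n\ge2$ the $n$-th cumulant of the position per unit time, are
\begin{equation}\label{pred}
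2-\frac{\pi^2}{\ln^2N}+\frac{6\pi^2\ln\ln N}{\ln^3N}+\cdots
\qquad\text{and}\qquad \frac{2\pi^2\,n!\,\zeta(n)}{\ln^3N}+\cdots .
\end{equation}
The term in $\ln^{-2}N$ was established in \cite{BG} for branching random walks with $N$ particles and in \cite{MMQ} for the noisy FKPP equation. The time scale $\ln^3N$ was obtained in \cite{BBS} for a BBM with absorption. Maillard \cite{Ma} proved the corresponding L\'evy fluctuations for the BBM with $N$ particles.

This paper concerns the $L$-BBM \cite{BDMM,Pa}. Let $M_t$ be the position of the rightmost particle, which we call the leader. Every particle that touches the barrier $M_t-L$ is killed. One expects \eqref{pred} to hold with $L$ in place of $\ln N$. To our knowledge there are two results in this direction.
\begin{itemize}
\item Pain \cite{Pa} proved that $M_t/t$ converges almost surely to a constant $v_L$, which does not depend on the initial configuration, and that $v_L=2-\pi^2/L^2+o(L^{-2})$.
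\item Derrida and Shi \cite{DS} showed that positive deviations have a large deviation function, and bounded it at fixed velocities $v>2$. They left open the negative deviations.
\end{itemize}
The model has two specific difficulties. It is not monotone, since an extra particle can cause the death of all the others. Moreover the barrier follows a single particle, so that its rapid fluctuations do not become small as $L\to\infty$.

We prove three results.

\begin{enumerate}
\item {\bf The velocity.}

\begin{theorem}\label{T1}
There is a real constant $\kappa$ such that, as $L\to\infty$,
\[
v_L=2-\frac{\pi^2}{L^2}+\frac{2\pi^2\,(3\ln L+\kappa)}{L^3}+o\Big(\frac1{L^3}\Big).
\]
\end{theorem}

\item {\bf The large deviation function.}
For $\theta<1$ and $u\in\R$ let
\begin{equation}\label{Psi}
\Psi(\theta)=2\pi^2\theta\Big(\Gamma'(1)-\frac{\Gamma'(1-\theta)}{\Gamma(1-\theta)}\Big),
\qquad
I(u)=\sup_{-\gamma\le\theta<1}\big(\theta u-\Psi(\theta)\big).
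\end{equation}
Near $0$ one has $\Psi(\theta)=2\pi^2\sum_{n\ge2}\zeta(n)\theta^n$, which generates the cumulants in \eqref{pred}. We write $a_{L,t}\leadsto a$ when $\lim_{L\to\infty}\limsup_{t\to\infty}|a_{L,t}-a|=0$.

\begin{theorem}\label{T2}
Start from any finite configuration, which may depend on $L$.

{\rm (i)} For $-\gamma<\theta<1$,
\[
L^3\Big(\frac1t\ln\E\, e^{\theta M_t}-\theta v_L\Big)\leadsto\Psi(\theta).
\]

{\rm (ii)} For $u>0$,
\[
\frac{L^3}t\ln\P\Big(\frac{M_t}t\ge v_L+\frac u{L^3}\Big)\leadsto-I(u),
\qquad
\frac{L^3}t\ln\P\Big(\frac{M_t}t\le v_L-\frac u{L^3}\Big)\leadsto-I(-u).
\]

{\rm (iii)} For $-2\gamma<v<2$, one has $\ t^{-1}\ln\P(M_t\le vt)\leadsto-\psi_{\rm BBM}(v)$.
\end{theorem}

Because of the constraint $\theta\ge-\gamma$ in \eqref{Psi}, the function $I$ is the Legendre transform of $\Psi$ only for $u\ge\Psi'(-\gamma)$. Below this value it is linear, with slope $-\gamma$. The threshold cannot be read from the cumulants, since $\Psi$ is analytic at $-\gamma$.

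\item {\bf The fluctuations.}
To average out the rapid motion of the leader, we measure the position by $\overline X_t=\ln\sum_ie^{x_i(t)}$, where the sum runs over the living particles.

\begin{theorem}\label{T3}
Start from one particle, and let $t_L\ge L^{5/2}$. As $L\to\infty$, the finite-dimensional distributions of
\[
\big(\overline X_{t_L+uL^3}-\overline X_{t_L}-v_L\,uL^3\big)_{u\ge0}
\]
converge to those of the L\'evy process $\mathcal L$ with $\E\,e^{\theta\mathcal L_u}=e^{u\Psi(\theta)}$. This process is centred, has no Gaussian part, and has L\'evy measure $2\pi^2e^y(e^y-1)^{-2}dy$ on $(0,\infty)$.
\end{theorem}
\end{enumerate}

Several of our tools have a long history. Sine weights in a strip are used as in \cite{BBS,Ma}. Products of travelling waves over the particles go back to McKean \cite{McK}; for waves slower than the critical one see \cite{HHK,DSi}. Adding independent marks to the last generation is the subject of \cite{BaG}. Our reference Poisson system is modelled on the auxiliary process of \cite{ABK}. Restarting from the leader when it gets ahead is an idea of \cite{Pa}, and the mechanism behind the exponent $\gamma$ is that of \cite{DS2}. The new steps are estimates that hold for every configuration and replace monotonicity (Section \ref{S3}), and the averaging of the barrier (Section \ref{S44}).

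Section \ref{S2} is heuristic and is not used in the proofs.

\section{The physical picture}\label{S2}

\subsection{The bulk and the barrier}

Work in the frame of the front, with the leader near $0$. After multiplication by $e^x$, the density of particles is close to $Z\,(L/\pi)\sin(\pi|x|/L)$, with an amplitude $Z$ that varies slowly. The leader is at $\ln Z+O(1)$. A particle must go about $3\ln L$ further to found a family comparable with the whole population. The effective width of the front is therefore $L+3\ln L$.

During a time much shorter than $L^2$, nothing crosses the population from one end to the other. The particles at the back then face a random wall which is independent of them. All that matters is the mean position at which they are absorbed. By translation invariance, this position is $\ln Z-L$ plus a constant.

\subsection{The function $\Psi$}

Give each particle an independent mark whose law is a travelling wave, and let $M^*$ be the largest marked position. Given the configuration, the probability that $M^*\le a$ is close to $e^{-z}$, where $z=Ze^{-a}$. Without killing, this probability would be a martingale. Killing increases it at the rate
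\[
2\pi^2L^{-3}\,e^{-z}\,z\,(\ln z+\text{constant}).
\]
Integrating against $e^{\theta a}da$ produces $\Gamma(1-\theta)$ and $\Gamma'(1-\theta)$, and hence \eqref{Psi}.

\subsection{Negative deviations}

A single fast particle can eliminate all the others, at a cost that does not grow with $t$. It can then refrain from branching and move at velocity $-2\gamma$. Per unit time this costs $1+\gamma^2$ and creates a delay $2+2\gamma$. The ratio of these two numbers is $\gamma$. Once the slope of the Legendre transform of $\Psi$ exceeds $\gamma$ in absolute value, it is cheaper to spend part of the time in this one-particle state.

\section{Proof: Estimates valid for every configuration}\label{S3}

\subsection{Notation and classical facts}

Throughout, $L$ is large. The constants $c,C>0$ may depend on the exponent $\theta$, but not on $L$ or on the configuration. Put
\[
h=(\ln L)^8,\quad H=h^5,\quad \ell=L+H,\quad \omega=\frac{\pi^2}{\ell^2},\quad \lambda=\sqrt{1-\omega},\quad t_*=L^2\ln^2L,\quad T=2t_* .
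\]
Note that $H=L^{o(1)}$. Unless we say otherwise, \emph{positions are measured in the frame moving at velocity $2\lambda$}.

The $L$-BBM $(\xi_t)$, with filtration $(\F_t)$, is realised as a subset of an ordinary BBM, which we call free. The leader $M_t$ is continuous. A particle at $x$ has \emph{weight} $e^{\lambda x}$, and we set
\[
q_t=\sum_ie^{\lambda x_i(t)}\delta_{x_i(t)},\qquad X_t=\lambda^{-1}\ln q_t(\R),\qquad g_t=X_t-M_t\ge0 .
\]
For an interval $J=[j_0,j_1]$, let $S_J(x)=\frac{|J|}\pi\sin\frac{\pi(x-j_0)}{|J|}\,{\bf 1}_J(x)$ and $\omega_J=\pi^2/|J|^2$. If $J\subset J'$ then $S_J\le S_{J'}$.

Let $W$ be a driftless Brownian motion of variance $2t$, started from $x$ under $\P_x$. Start a free BBM from $x$, and stop each line of descent at a stopping time $\tau\le t$ of its own path. Let $\Sigma=\sum_ie^{\lambda x_i}\varphi(\text{path of }i)$, where the sum is over the stopped particles. The many-to-one formula reads
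\begin{equation}\label{m1}
\E\,\Sigma=e^{\lambda x}\,\E_x[e^{\omega\tau}\varphi(W)] .
\end{equation}
Suppose that $|\varphi|\le1$, that $x\le m$, and that the lines are stopped at the latest on reaching $m$. Summing over the last common ancestor of two particles gives
\begin{equation}\label{m2}
\E\,\Sigma^2\le C(1+t)\,e^{3\omega t}\,e^{\lambda m}\,e^{\lambda x}.
\end{equation}
For several initial particles, the sum of these bounds controls the variance.

We also use three classical estimates. Let $M^\circ_t$ be the maximum of a free BBM started from $0$, in the \emph{fixed} frame, and let $m_t=2t-\frac32\ln t$. For $t\ge1$ and $z\ge0$,
\begin{gather}
\P(M^\circ_t\le m_t-z)\le Ce^{-\gamma z},\qquad \P(M_t^\circ\ge m_t+z)\le C(1+z)e^{-z},\label{B1}\\
\P(M_t^\circ\ge m_t+z)\ge c\,z\,e^{-z}\qquad\text{if }1\le z\le\sqrt t.\label{B2}
\end{gather}
The bounds \eqref{B1} hold because the median of $M_t^\circ$ is $m_t+O(1)$ \cite{Br}, and because the tails around the median increase to those of the critical wave \cite{McK}. For \eqref{B2} see \cite{Br}.

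\subsection{The weight does not rise and the leader does not fall}

\begin{lemma}\label{L1}
For every initial configuration,
\[
\E\sup_{t\le T}e^{\theta(X_t-X_0)}\le e^h\quad(0<\theta<1),\qquad
\E\sup_{t\le T}e^{\theta(M_t-M_0)}\le e^h\quad(-\gamma<\theta<0).
\]
\end{lemma}

\begin{proof}
The process $e^{-\omega t}q_t(\R)$ is a non-negative supermartingale and $\omega T=O(\ln^2L)$. The first bound follows from the maximal inequality.

For the second, put $y=\ln^2L$ and $t_0=L^2/\ln^3L$. Cut time into stages. A stage ends when the leader has moved by $\pm y$, or after a time $t_0$ if this has not happened.

Consider a stage that starts with $M=0$, and the free BBM issued from the leader. Apply \eqref{B1} at integer times, and follow one line of descent in between. This shows that the maximum of this BBM stays above $-y$ up to time $t_0$, except with probability $e^{-(\gamma-o(1))y}$. By \eqref{m1}, the probability that one of its particles visits $-L/2$ and then $-y$ before time $t_0$ is at most $Ce^{y-L^2/(16t_0)}$, which is smaller. During the stage the barrier is below $-L/2$. Outside these two events the free maximum is therefore attained by a living particle, and the stage cannot end at $-y$.

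If $\Delta$ is the displacement of the leader during a stage, we conclude that
\[
\E[e^{\theta\Delta};|\Delta|=y]\le e^{-|\theta|y}+e^{-(\gamma-|\theta|-o(1))y}\le\tfrac14,\qquad \E[e^{\theta\Delta};|\Delta|<y]\le e^y .
\]
At most $T/t_0=2\ln^5L$ stages of the second kind are completed before $T$. Summing over all sequences of stages, the expectation in the lemma is at most $e^y\sum_{k\le T/t_0}(4/3)^{k+1}e^{ky}\le e^h$.
\end{proof}

\subsection{The leader catches up with the weight}

\begin{lemma}\label{L2}
Let $y=Kh$, with $K\ge13$ fixed. For every initial configuration, with probability at least $1-e^{-y/4}$ one has $g_T\le\max(7y,\,g_0-2y)$.
\end{lemma}

\begin{proof}
Take $M_0=0$ and $m=4y$. Apply Lemma \ref{L1} with $\theta=\pm\frac13$. Outside an event of probability $3e^{h-y/3}$, the following holds up to time $T$: we have $X_t\le X_0+y$ and $M_t\ge-y$, and the leader stays above $3y$ once it has reached $m$. If it does reach $m$, then $g_T\le g_0-2y$.

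Suppose that it does not. Let $B=[m-L+1,m]$. For a particle at $x\in B$, count its free descendants that reach $m$ within time $L^2$ without touching $m-L$. By \eqref{m1} and \eqref{m2}, this number has mean at least $cL^{-1}e^{\lambda(x-m)}$ and second moment at most $CL^2e^{\lambda(x-m)}$. It is thus non-zero with probability at least $cL^{-4}e^{\lambda(x-m)}$. Such descendants cannot be killed before the leader reaches $m$. By independence, up to an event of probability $T\exp(-cL^{-4}e^{\lambda y})$, we may assume that
\[
q_j(B)\le e^{\lambda(m+y)}\qquad\text{at all integer times }j\le T-L^2 .
\]

A particle alive at time $T$ is then of one of two kinds.
\begin{itemize}
\item It has an ancestor in $B$ at an integer time $j$ at which this bound holds. The mean total weight of such particles is at most $Te^{\omega T}e^{\lambda(m+y)}$.
\item Its ancestors lie in $[-L-y,\,m-L+1]$ at all integer times up to $T-L^2$. By \eqref{m1}, the mean total weight of such particles is at most $q_0(\R)e^{\omega T-cT/y^2}$.
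\end{itemize}
By Markov's inequality, $X_T\le\max(6y,X_0-L)$ outside a further event of probability $2e^{-y/2}$. Since $M_T\ge-y$, the lemma follows.
\end{proof}

For $-\gamma<\theta<1$ put
\[
V_t=\max(e^{\theta X_t},e^{\theta M_t}),\qquad U_t=\min(e^{\theta X_t},e^{\theta M_t}).
\]
Lemma \ref{L1} and Jensen's inequality give
\begin{equation}\label{UV}
\E V_t\le e^hV_0,\qquad \E U_t\ge e^{-C_1h}U_0\qquad(t\le T).
\end{equation}
The next lemma shows that $g_t$ is small at all times, even under exponential weighting.

\begin{lemma}\label{L3}
For $-\gamma<\theta<1$ there is $\beta>0$ such that, for all $t\ge0$ and all initial configurations,
\[
\E[V_te^{\beta g_t}]\le e^{Ch}\,\big(1+2^{-t/T}e^{g_0}\big)\,\E U_t .
\]
\end{lemma}

\begin{proof}
For $\beta$ small and $p>1$ close to $1$, Lemma \ref{L1} and H\"older's inequality give
\[
\E[(V_te^{\beta g_t})^p]\le e^h(V_0e^{\beta g_0})^p\qquad(t\le T).
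\]
Let $K_1=C_1+1$ and apply Lemma \ref{L2} with $K$ large. Use \eqref{UV} on the event of that lemma, and H\"older's inequality on its complement. We get
\[
\E[V_Te^{\beta g_T}]\le e^{Ch}V_0+e^{-K_1h}V_0e^{\beta g_0}\le e^{C'h}U_0+2e^{-K_1h}V_0e^{\beta g_0}.
\]
For the last step, recall that $V=Ue^{|\theta|g}$ and distinguish whether $\beta g_0\le(C+K_1)h$ or not.

By the Markov property and \eqref{UV}, the ratio $r(t)=\E[V_te^{\beta g_t}]/\E U_t$ satisfies $r(t+T)\le e^{Ch}+\frac12r(t)$. For $t\le T$ we have $r(t)\le e^{Ch+g_0}$, provided that $|\theta|+\beta\le1$. The lemma follows by iteration.
\end{proof}

\section{Proof: The one-step estimate}\label{S4}

\subsection{General strategy}

We look for a function of the configuration which behaves like $e^{\theta M}$ under translations and whose mean evolves in a simple way. It is built from a travelling wave.

\begin{lemma}\label{L4}
The equation $w''-2\lambda w'+w(1-w)=0$ has a solution which increases from its last zero to $w(+\infty)=1$. Set $w=0$ to the left of this zero, and let $A=2\pi^2L^{-3}$. One can translate $w$ so that
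\begin{align}
w(x)&=Ae^{\lambda x}\big(S(x)+O(e^{(x-x_+)/2})\big) && (x\le x_+),\label{w1}\\
w(x)&\asymp Ae^{\lambda x}\min(x-x_-,\,1+|x_+-x|) && (x_-+1\le x\le x_++C),\label{w2}\\
1-w(x)&\le Ce^{-\gamma(x-x_+)} && (x\in\R).\label{w3}
\end{align}
Here $x_+=3\ln L+\kappa_0+o(1)$ for a constant $\kappa_0$, and $x_-=x_+-\ell$, $S=S_{[x_-,x_+]}$.
\end{lemma}

\begin{proof}
Take the stable manifold of the saddle point $(w,w')=(1,0)$, normalised by $w(0)=\frac12$. It depends continuously on $\lambda$. The rate of approach to $1$ is $\sqrt{\lambda^2+1}-\lambda\ge\gamma$, and $w'$ cannot vanish while $0<w<1$. For $\lambda=1$ this is the critical wave, which is equivalent to $\alpha|x|e^x$ at $-\infty$ for some $\alpha>0$.

The function $\phi=e^{-\lambda x}w$ solves $\phi''+\omega\phi=e^{\lambda x}\phi^2$. Apply variation of constants from a fixed, very negative point. This gives $|\phi(x)|\le C(1+|x|)$ for $x\le0$, uniformly in $L$, and then
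\[
\phi(x)=\alpha_L\,\omega^{-1/2}\sin\big(\omega^{1/2}(\beta_L-x)\big)+O(e^{x/2}).
\]
By dominated convergence, $\alpha_L\to\alpha$ and $\beta_L$ converges. Translating by $\lambda^{-1}\ln(\alpha_L/A)$ gives the lemma.
\end{proof}

In particular $w(x)\le CLAe^{\lambda x}$ for all $x$. Let $\zeta_i$ be independent marks with $\P(\zeta_i>y)=w(-y)$. For a configuration $\xi=(x_i)$, put $M^*=\max_i(x_i+\zeta_i)$. Averaging over the marks only, define
\[
G^a(\xi)=\P(M^*\le a)=\prod_i\big(1-w(x_i-a)\big),\qquad F_\theta(\xi)=\E\,e^{\theta M^*}.
\]
In this section $\theta\in(-\gamma,1)$ and $\theta\ne0$. We have
\begin{equation}\label{Fint}
F_\theta=\theta\int e^{\theta a}(1-G^a)\,da\quad(\theta>0),\qquad F_\theta=|\theta|\int e^{\theta a}G^a\,da\quad(\theta<0),
\end{equation}
and $F_\theta^p\le F_{p\theta}$ for $p>1$. Compare $M^*$ from below with the marked leader, and from above through $e^{\lambda M^*}\le\sum_i e^{\lambda(x_i+\zeta_i)}$. Lemma \ref{L4} and Jensen's inequality then give
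\begin{equation}\label{FUV}
L^{-C}U\le F_\theta\le L^CV .
\end{equation}

We next define the quantity that accounts for the barrier. For a continuous function $b$ on $[0,s]$, let $\tau_b$ be the first time $t$ at which $W_t\le b(t)$, and put
\[
\K_s(b)=\frac1s\int_0^\infty y\,\E_y[b(\tau_b);\,\tau_b\le s]\,dy .
\]
Let $\Pi$ be a Poisson process of intensity $|x|e^{-x}dx$ on $(-\infty,0)$. Start a free BBM from each of its points, and let $M_t^\Pi$ be the overall maximum in the frame moving at velocity $2$. Let $b^\Pi$ be $M^\Pi$ truncated to $[-\ln^2s,\ln^2s]$, and set
\begin{equation}\label{kappa1}
\kappa_1(s)=\E\,\K_s(b^\Pi).
\end{equation}
This function does not depend on $L$.

\begin{proposition}\label{P}
For each $\theta$ there are $\eta\in(0,\frac1{100}]$ and $c>0$ with the following property. Uniformly over initial configurations with $g_0\le h^2$, and over $s\in[L^{2-2\eta},L^{2-\eta}]$,
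\[
\E F_\theta(\xi_{t_*+s})=\Big(1+\frac s{L^3}\big[\Theta+O(L^{-c})\big]\Big)\,\E F_\theta(\xi_{t_*}),
\]
where
\[
\Theta=-2\pi^2\theta\Big(\frac{\Gamma'(1-\theta)}{\Gamma(1-\theta)}+\kappa_1(s)+H-x_+\Big).
\]
\end{proposition}

The proof has three parts. We express the change of $\E F_\theta$ through the killed particles, and bound it crudely. We then show that the profile is close to a sine at time $t_*$. Finally we compute the mean position at which particles are killed.

For the rest of the section, $M_0=0$ and $g_0\le h^2$. Let $\rho$ be the first time at which $M_t\le-H/10$ or $X_t\ge H/10$. By Lemma \ref{L1} and \eqref{FUV}, for $t\le T$,
\begin{equation}\label{crude}
\P(\rho\le T)\le e^{-cH},\qquad e^{-Ch^2}\le\E F_\theta(\xi_t)\le e^{Ch^2}.
\end{equation}
A random variable is called \emph{negligible} if the mean of its absolute value is at most $e^{-ch^4}$.

\subsection{The killed particles}

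Let $L^2\le t'\le t\le T$, and write $G^a_t=G^a(\xi_t)$. Put $K^a=-\sum\ln(1-w(x-a))$, where the sum is over the positions $x$ of the deaths that occur during $(t',t]$. Define
\[
\D(t',t)={\bf 1}_{\{\rho>t\}}\int_{|a|\le h^4}e^{\theta a}\,G^a_t\,(1-e^{-K^a})\,da .
\]

\begin{lemma}\label{L5}
Up to negligible terms,
\begin{equation}\label{drift}
\E[F_\theta(\xi_t)\,|\,\F_{t'}]=F_\theta(\xi_{t'})-\theta\,\E[\D(t',t)\,|\,\F_{t'}],
\qquad 0\le\D(t',t)\le L^{-1+o(1)}F_\theta(\xi_t).
\end{equation}
\end{lemma}

\begin{proof}
Let $|a|\le h^4$. Before $\rho$, all the points $x_i-a$ lie where $w>0$. By the wave equation, $G^a_te^{-K^a}$ is then a bounded martingale in $t$, up to time $\rho$. Indeed a death leaves this product unchanged. In \eqref{Fint}, the part $|a|>h^4$ is at most $e^{-ch^4}(1+F_{p\theta})$ for some $p>1$. By \eqref{crude} this part is negligible, and so is the contribution of $\{\rho\le t\}$. This proves the identity.

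For the bound, let $J=[-L+H,-H^2]$ and $Q_t=\int S_J\,dq_t$. Let $R=L/H$ and $\phi(x)=\phi_0((x+L)/R)$. Here $\phi_0\ge0$ is smooth, is supported in $[-2,2]$, and equals $\cos$ on $[-1,1]$.

By It\^o's formula, $\int\phi\,dq_t$ is the sum of a drift with rate $\int(\phi''+\omega\phi)\,dq_t$, negative jumps at the deaths, and a martingale. The same holds for $Q_t$, except that there are no deaths in $J$ before $\rho$, and the corners of $S_J$ add non-negative terms. Both test functions vanish above $-H^2$. The brackets of the two martingales at time $\rho\wedge T$ are therefore at most $L^Ce^{H-\lambda H^2}$. Outside an event of probability $e^{-H^2/4}$, both martingales stay below $e^{-H^2/4}$ in absolute value. We work outside this event, before $\rho\wedge T$, and omit additive errors $O(e^{-H^2/5})$.

Since $(\omega_J-\omega)T\to0$, we have $Q_u\le2Q_t$ for all $u\le t$. On the region occupied by the particles,
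\[
\phi''+\omega\phi\le-\frac{\phi}{2R^2}+\frac{C}{R^3}\,S_J .
\]
Integrate first over $[0,L^2]$. The initial value is damped by $e^{-H^2/2}$, so that $\int\phi\,dq_{L^2}\le CQ_t/R$. Now integrate over $[L^2,t]$, and use $\phi\ge\frac12$ at the barrier. The total weight killed during this period is at most
\[
C(R^{-1}+TR^{-3})\,Q_t=L^{-1+o(1)}Q_t .
\]

By \eqref{w1}, a death at $x$ contributes at most $CHAe^{\lambda(x-a)}$ to $K^a$, whereas $-\ln G^a_t\ge cAe^{-\lambda a}Q_t$. Hence
\[
K^a\le L^{-1+o(1)}|\ln G_t^a|+e^{-H^2/6}.
\]
For $0<G\le1$ one has $G|\ln G|\le\min(1-G,\ HG+e^{-H/2})$. The bound now follows from \eqref{Fint}.
\end{proof}

\subsection{Relaxation of the profile}

Define $\Phi(\xi)$ by $\sum_iw(x_i-\Phi)=\frac12$. By Lemma \ref{L4}, we have $M-x_+-C\le\Phi\le X+C$.

\begin{lemma}\label{L6}
If $\Phi(\xi)=0$ and $|M|\le H/2$, then $c\le F_\theta(\xi)\le L^{o(1)}$.
\end{lemma}

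\begin{proof}
The lower bound holds because $\frac12\le G^0\le e^{-1/2}$.

All particles lie in $[x_-+1,x_++C]$. So \eqref{w1} and \eqref{w2} give $1-G^a\le C(1+a)e^{-\lambda a}$ for $a\ge0$. This settles the case $\theta>0$.

For $\theta<0$, let $r=\sqrt{\ln L}$. If $M\ge x_+-r$, then $G^{-a}\le Ce^{\gamma(r-a)}$ by \eqref{w3}. Otherwise \eqref{w2} gives $\sum_iw(x_i+r)\ge ce^{\lambda r}/r\ge H^2$. In that case $G^{-a}\le\min(e^{-H^2},Ce^{\gamma(H-a)})$ for $a\ge r$. In both cases $F_\theta\le Ce^r$.
\end{proof}

Fix $p>1$ with $p\theta\in(-\gamma,1)$. We use \eqref{drift} for the exponents $\theta$, $p\theta$ and $-\frac14$, with $t',t\in\{L^2,t_*,t_*+s\}$. Let $\mathcal A\in\F_{L^2}$ be the event on which:
\begin{itemize}
\item $\rho>L^2$ and $|\Phi(\xi_{L^2})|\le h^3$;
\item the conditional probability of $\{\rho\le T\}$, and the conditional means of the absolute values of these finitely many negligible terms, are at most $e^{-ch^4}$, with a smaller $c$.
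\end{itemize}
Lemma \ref{L1} and Markov's inequality give $\P(\mathcal A^c)\le e^{-ch^3}$. By \eqref{crude} and H\"older's inequality, $\mathcal A^c$ carries a fraction at most $e^{-ch^3}$ of $\E F_\theta(\xi_t)$. It therefore suffices to prove Proposition \ref{P} conditionally on $\F_{L^2}$, on $\mathcal A$.

\emph{Until the end of Section \ref{S4}, we use this conditional law, and we shift the origin so that $\Phi(\xi_{L^2})=0$.} Before $\rho$ we now have $|M_t|\le H/9$ and $X_t\le H/9$. The range of $a$ in $\D$ moves by at most $h^3$. By Lemmas \ref{L5} and \ref{L6},
\begin{equation}\label{mom}
c\le\E F_{\theta'}(\xi_t)\le L^{o(1)}\qquad\text{for }\theta'\in\{\theta,p\theta,-\tfrac14\},\quad t\in\{t_*,t_*+s\}.
\end{equation}

In the new coordinates let $J=[-L+H,-H^2]$. Cut $J$ into equal \emph{bins}, of length between $1/(2L)$ and $1/L$. Put $t_2=2L^2$ and
\[
Z=\int S_J\,dq_{t_2}\Big/\int S_J^2\,dx .
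\]
A free descendant of $\xi_{t_2}$ is \emph{inner} at time $t$ if its path stays in $J$ during $[t_2,t]$. If $\rho>t$, all inner particles are alive. For $t\in\{t_*,t_*+s\}$, let $\G_t$ be the event on which the following four properties hold.
\begin{itemize}
\item[(a)] $\rho>t$.
\item[(b)] In each bin $B$, the inner particles have weight $(1+O(L^{-1/2}))\,Z\int_BS_J+O(e^{-H})$.
\item[(c)] The other living particles have total weight at most $L^{3/2}$.
\item[(d)] $L^{-1/50}\le Z\le L^{1/50}$.
\end{itemize}

\begin{lemma}\label{L7}
We have $\P(\G_t^c)\le L^{-1/300}$. On $\G_t$, for $-\ln L\le a\le H/4$, the three ratios
\begin{equation}\label{gumbel}
\frac{-\ln G^a_t}{Ze^{-a}},\qquad\frac{F_\theta(\xi_t)}{\Gamma(1-\theta)Z^\theta},\qquad\frac{\pi^2q_t(\R)}{2L^2Z}
\end{equation}
are equal to $1+O(L^{-1/3})$.
\end{lemma}

\begin{proof}
Let $x_1=x_++\frac1{100}\ln L$ and $J'=[x_-,x_1+1]$. Let $\rho'$ be the minimum of $\rho$ and of the first time after $L^2$ at which a particle reaches $x_1$. Since $\Phi=0$, \eqref{w2} gives $\int S_{J'}\,dq_{L^2}\le CL^3\ln L$.

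Up to time $\rho'$, the process $e^{(\omega_{J'}-\omega)t}\int S_{J'}\,dq_t$ is a supermartingale, and $|\omega_{J'}-\omega|T\to0$. A particle at $x_1$ contributes at least $cL^{3+1/100}$ to the integral. Hence $\P(\rho'\le T)\le L^{-1/100+o(1)}$.

The heat kernel killed outside $J'$ is at most $CL^{-3}S_{J'}(x)S_{J'}(y)$ at time $L^2$. By \eqref{m1},
\begin{equation}\label{dens}
\E[q_{t_2}(dx);\,\rho'>t_2]\le C(\ln L)\,S_{J'}(x)\,dx .
\end{equation}
With Markov's inequality, this gives the upper bound in (d).

Let $u=t-t_2$, which is of order $L^2\ln^2L$. The heat kernel killed outside $J$ equals
\[
e^{-\omega_Ju}\,\frac{S_J(x)S_J(y)}{\int S_J^2}\,\big(1+O(e^{-\omega_Ju})\big),
\]
and $(\omega_J-\omega)u=L^{-1+o(1)}$. Given $\F_{t_2}$, the mean weighted density of inner particles is thus $ZS_J(1+L^{-1+o(1)})$. By \eqref{m2}, the variance of the weight in a bin is at most $e^{-H^2/2}$. This gives (b), outside an event of probability $e^{-H}$.

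On $\{\rho'>t\}$, the other particles have stayed in $J'$ but not in $J$. By \eqref{dens} and $S_{J'}\ge S_J$, their mean weight on this event is at most
\[
C\ln L\,\Big(e^{(\omega-\omega_{J'})u}\int S_{J'}-e^{(\omega-\omega_J)u}\int S_J\Big)\le L^{1+o(1)} .
\]
This gives (c), outside an event of probability $L^{-1/2+o(1)}$.

Assume (a), (b) and (c), and let $-\ln L\le a\le H/4$. By (c), no particle is above $\frac32\ln L+1$, so each $w(x_i-a)$ is at most $L^{-1/2+o(1)}$. On $J$ one has $S(x-a)=S_J(x)+O(H^2)$, and $A\int S_J^2=1+L^{-1+o(1)}$. Therefore
\[
-\ln G^a_t=e^{-a}\big(Z(1+O(L^{-2/5}))+O(L^{-1/2})\big).
\]
If $Z<L^{-1/50}$, this formula forces $F_{-1/4}(\xi_t)\ge cL^{1/200}$. By \eqref{mom}, this has probability at most $L^{-1/200+o(1)}$. The bound on $\P(\G_t^c)$ follows.

On $\G_t$, the same formula gives the first ratio. The second follows from \eqref{Fint}, using $1-G^a_t\le L^Ce^{-\lambda a}$ for $a>H/4$, and $G_t^a\le\min(e^{-\sqrt L},Ce^{\gamma(a+H)})$ for $a<-\ln L$. The third follows from (b) and (c).
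\end{proof}

\subsection{The mean position of the barrier}\label{S44}

We condition on $\F_{t_*}$, on the event $\G_{t_*}$, and look at the next $s$ units of time. Call an event \emph{rare} if its probability decays faster than every power of $L$.

Split the particles present at time $t_*$ into a front group, above $-L/2$, and a back group. Let $\widetilde M_u$, $0\le u\le s$, be the maximum of the free descendants of the front group. Let $b(u)$ be $\widetilde M_u-\ln Z$, truncated to $[-H,H]$.

During time $s$, the path of $W$ has oscillation larger than $L/3$ with probability at most $e^{-cL^\eta}$. By \eqref{m1}, outside a rare event:
\begin{itemize}
\item no free line of descent goes from below $-L/2$ up to $-H^2$;
\item on $\{\rho>t_*+s\}$, the descendants of the front group that are killed have total weight at most $1$.
\end{itemize}
By the first property, on $\{\rho>t_*+s\}$ the leader is exactly $\widetilde M$. The descendants of the back group are then killed on the curve $\ln Z+b-L$, \emph{which is independent of their motion}.

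Write the position of a death as $x=\ln Z-L+y$, and put $N_k=\sum e^{\lambda x}y^k$ for $k=0,1$, the sum being over the deaths in the time window. We claim that, on $\{\rho>t_*+s\}$ and outside a rare event,
\begin{equation}\label{N}
N_0=Zs\,\big(1+O(L^{-\eta+o(1)})\big),\qquad N_1=Zs\,\big(\K_s(b)+O(L^{-\eta+o(1)})\big).
\end{equation}
Given $b$, apply \eqref{m2} to the back group, with $m=-H^2$. It shows that $N_k$ is within $O(1)$ of
\[
\int_{x<-L/2}q_{t_*}(dx)\,\E_{x+L-\ln Z}\big[e^{\omega\tau_b}\,b(\tau_b)^k;\,\tau_b\le s\big].
\]
We estimate this integral as follows.
\begin{itemize}
\item We have $e^{\omega\tau_b}=1+O(L^{-\eta})$.
\item The particles in (c), and those within $2H$ of $\ln Z-L$, contribute $O(HL^{3/2})$.
\item For $y\ge2H$, reflection coupling shows that $\E_y[b(\tau_b)^k;\tau_b\le s]$ is $CH$-Lipschitz in $y$. So (b) allows us to replace $q_{t_*}$ by $ZS_J(x)dx$, where $S_J(x)=y+O(H+y^3/L^2)$.
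\end{itemize}
Comparison with constant barriers gives
\begin{equation}\label{flux}
\int_0^\infty y\,\P_y(\tau_b\le s)\,dy=s+O(H\sqrt s).
\end{equation}
Since $Zs\ge L^{2-2\eta-1/50}$, this proves \eqref{N}.

\begin{lemma}\label{L8}
On $\G_{t_*}$, $\ \E[\K_s(b)\,|\,\F_{t_*}]=\kappa_1(s)+O(L^{-\eta/3})$.
\end{lemma}

\begin{proof}
\emph{Step 1: a comparison inequality.} Let $b_1,b_2$ be continuous with values in $[-H,H]$, and let $0\le\varepsilon\le1$. Suppose that $b_1\le b_2+\varepsilon$, except on $n$ of the unit intervals $[j,j+1]$. We show that
\begin{equation}\label{comp}
\K_s(b_1)\le\K_s(b_2)+\varepsilon+CH^3\big(n/s+s^{-1/2}\big).
\end{equation}
Put $b_3=b_2+\varepsilon$. By translation and \eqref{flux}, $\K_s(b_3)=\K_s(b_2)+\varepsilon+O(H^2/\sqrt s)$. For $y>H+1$ and $i=1,3$, optional stopping gives
\[
\E_y[b_i(\tau_{b_i})+2H;\,\tau_{b_i}\le s]=y+2H-\E_y[W_s+2H;\,\tau_{b_i}>s].
\]
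The value for $i=1$ therefore exceeds the value for $i=3$ by at most $\E_y[W_s+2H;\,\tau_{b_1}\le s<\tau_{b_3}]$. On this event $\tau_{b_1}$ lies in an exceptional interval, and $W$ stays above $-2H$. By optional stopping again, the excess is at most $3H$ times the probability that $\tau_{b_1}$ lies in an exceptional interval.

The measure $(y+H)dy$ on $(-H,\infty)$ is invariant for $W$ killed at $-H$. Hence, for each $j$,
\[
\int_0^\infty y\,\P_y(\tau_{b_1}\in[j,j+1])\,dy\le\int_{-H}^\infty(y+H)\,\P_y\Big(\inf_{[0,1]}W\le H\Big)dy+CH^2\le CH^2 .
\]
Together with \eqref{flux}, this proves \eqref{comp}.

\emph{Step 2: coupling with $\Pi$.} Measure positions from $\ln Z$. Call \emph{main} the inner particles of those bins whose depth below this origin is between $L^{1/2}$ and $L^{1-\eta/4}$. They belong to the front group. By (b) and (d), such a bin $B$ contains
\[
\big(1+O(L^{-\eta/2})\big)\int_B|x|e^{-x}dx
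\]
main particles, and this number exceeds $e^{\sqrt L}$. Put $\varepsilon=L^{-\eta/3}$. Outside a rare event, each of these bins contains more points of $\Pi+\varepsilon$, and fewer points of $\Pi-\varepsilon$, than main particles.

This provides two couplings. In the first, every main particle is matched with a point of $\Pi+\varepsilon$ in its bin. In the second, every point of $\Pi-\varepsilon$ in these bins is matched with a main particle. Matched particles are given the same BBM. The width of the bins and the difference $(2-2\lambda)s$ between the two frames are both $o(\varepsilon)$.

\emph{Step 3: the remaining particles.} Consider the particles of the front group that are not main, and the points of $\Pi-\varepsilon$ outside these bins. By \eqref{m1}, it is rare that one of those deeper than $\frac12L^{1-\eta/4}$ has a descendant reaching $-H$ before time $s$. The others have total weight at most $CL^{3/2+1/50}$, in mean in the case of $\Pi$.

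Fix a unit interval in $[L^{7/4},s]$. If their descendants exceed $-\frac1{100}\ln L$ during this interval, then with probability at least $c$ one of them is above $-\frac1{100}\ln L-3$ at its end. By \eqref{B1}, the probability of this is at most
\[
CL^{3/2+1/50}\cdot L^{1+1/100}\cdot(L^{7/4})^{-3/2}\le L^{-1/11}.
\]

On the other hand, apply \eqref{B2} to the points of $\Pi$ at depth between $\sqrt j/4$ and $\sqrt j/2$. For integers $j\in[L^{7/4}-1,s]$, we get
\[
\P\big(M_j^\Pi\le-\tfrac1{400}\ln L\big)\le\exp(-cL^{1/400}).
\]
Follow one line of descent between integer times, and use a first moment bound from above. It follows that $M^\Pi$ stays in $[-\frac1{200}\ln L,\,\ln^2s]$ throughout $[L^{7/4},s]$, outside a rare event.

Consequently $b\le b^\Pi+2\varepsilon$ in the first coupling, and $b^\Pi\le b+2\varepsilon$ in the second, except on a set of unit intervals whose mean number is at most $C(L^{7/4}+sL^{-1/11})$. The lemma follows from \eqref{comp}.
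\end{proof}

\subsection{End of the proof of Proposition \ref{P}}

Let $\D=\D(t_*,t_*+s)$, and let $\G$ be the event $\G_{t_*}\cap\G_{t_*+s}$ deprived of the rare event in \eqref{N}. By Lemma \ref{L7}, \eqref{mom} and H\"older's inequality, there is $c_1>0$, independent of $\eta$, such that
\begin{equation}\label{bad}
\E[F_\theta(\xi_{t_*})+F_\theta(\xi_{t_*+s});\,\G^c]\le L^{-c_1}.
\end{equation}
Choose $\eta=\min(\frac1{100},\frac{c_1}3)$. By Lemma \ref{L5},
\[
\E[\D;\G^c]\le L^{-1-c_1+o(1)}\le sL^{-3}\,L^{-\eta+o(1)}.
\]

On $\G$, put $z=Ze^{-a}$. For a death at $x=\ln Z-L+y$ we have
\[
x-a-x_-=y+\ln z+H-x_+ .
\]
So \eqref{w1} and \eqref{N} give
\[
K^a=2\pi^2sL^{-3}\,z\,\big(\ln z+\K_s(b)+H-x_++O(L^{-\eta+o(1)})\big).
\]
By Lemma \ref{L7}, $G^a_{t_*+s}=\exp[-z(1+O(L^{-1/3}))]$ for $a\ge-\ln L$, and $G^a_{t_*+s}\le e^{-\sqrt L}$ for smaller $a$. We also have
\[
\int e^{\theta a}ze^{-z}\,da=Z^\theta\,\Gamma(1-\theta),\qquad\int e^{\theta a}ze^{-z}\ln z\,da=Z^\theta\,\Gamma'(1-\theta).
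\]
Using the second ratio in \eqref{gumbel}, we obtain on $\G$
\[
\D=\frac{2\pi^2s}{L^3}\,F_\theta(\xi_{t_*})\Big(\frac{\Gamma'(1-\theta)}{\Gamma(1-\theta)}+\K_s(b)+H-x_++O(L^{-\eta+o(1)})\Big).
\]
Take the expectation of the right-hand side over $\G$. By \eqref{bad}, we may replace $\G$ by $\G_{t_*}$. By Lemma \ref{L8}, we may then replace $\K_s(b)$ by $\kappa_1(s)$. By \eqref{bad} again, we may remove the restriction to $\G_{t_*}$. Since $\E F_\theta(\xi_{t_*})\ge c$, inserting the result in \eqref{drift} proves the proposition. \qed

\section{Proof: The three theorems}

\subsection{The generating function and the velocity}

Fix $\theta\in(-\gamma,1)$ with $\theta\ne0$, and let $f(t)=\E F_\theta(\xi_t)$. We apply Proposition \ref{P} at time $t-t_*$, on the event $\{g_{t-t_*}\le h^2\}$.

By \eqref{UV}, \eqref{FUV} and Lemma \ref{L3}, the complementary event contributes to $f(t)$ and to $f(t+s)$ at most
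\[
L^Ce^h\,\E[V_{t-t_*};\,g_{t-t_*}>h^2]\le e^{-ch^2}\,\E U_{t-t_*}\le e^{-c'h^2}f(t).
\]
This holds for all large $t$, and for all $t\ge t_*$ if $g_0\le h^{3/2}$. For these $t$ we thus have
\begin{equation}\label{rec}
f(t+s)=f(t)\exp\big(sL^{-3}[\Theta+O(L^{-c})]\big).
\end{equation}
Both $f(t)$ and $\E e^{\theta M_t}$ lie between $L^{-C}\E U_t$ and $L^C\E V_t$. By Lemma \ref{L3}, their ratio stays bounded away from $0$ and $\infty$ as $t\to\infty$. Returning to the \emph{fixed} frame, we get
\begin{equation}\label{growth}
\limsup_{t\to\infty}\Big|\frac1t\ln\E e^{\theta M_t}-2\lambda\theta-\frac\Theta{L^3}\Big|\le CL^{-3-c}.
\end{equation}

This estimate also shows that $\kappa_1$ has a limit. Indeed the growth rate does not depend on $s$. Taking $\theta=\frac12$, we get $|\kappa_1(s')-\kappa_1(s)|\le CL^{-c}$ whenever $s$ and $s'$ lie in $[L^{2-2\eta},L^{2-\eta}]$. Now $\kappa_1$ does not depend on $L$, so we may choose $L=s^{1/(2-3\eta/2)}$. This gives
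\[
|\kappa_1(s')-\kappa_1(s)|\le Cs^{-c/2}\qquad(s\le s'\le2s).
\]
Summing over dyadic scales, we see that $\kappa_1(s)$ converges to a finite limit $\kappa_1(\infty)$.

Put
\[
\kappa=\kappa_0-\kappa_1(\infty)-\Gamma'(1),\qquad\bar v=2-\frac{\pi^2}{L^2}+\frac{2\pi^2(3\ln L+\kappa)}{L^3}.
\]
Since $2\lambda=2-\pi^2/L^2+2\pi^2H/L^3+O(H^2/L^4)$, the auxiliary parameter $H$ cancels, and
\begin{equation}\label{cancel}
2\lambda\theta+L^{-3}\Theta=\theta\bar v+L^{-3}\big(\Psi(\theta)+o(1)\big).
\end{equation}
This is Theorem \ref{T2}(i) with $\bar v$ in place of $v_L$.

Since $M_t/t\to v_L$, Chernoff's bound with the exponents $\pm\theta$ gives
\[
\limsup_{L\to\infty}L^3|v_L-\bar v|\le\max\big(\Psi(\theta),\Psi(-\theta)\big)/\theta
\]
for small $\theta>0$. The right-hand side tends to $0$ with $\theta$. This proves Theorem \ref{T1} and Theorem \ref{T2}(i).

\subsection{The large deviation function}

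We stay in the fixed frame. The upper bounds on the probabilities in (ii) follow from (i) by Chernoff's bound. So does the upper bound in (iii), on letting $\theta\downarrow-\gamma$.

For the lower bounds, note that $\Psi$ is strictly convex and that $\Psi'(\theta)\to\infty$ as $\theta\to1$. Let $u=\Psi'(\theta)$ with $-\gamma<\theta<1$, and tilt the law by $e^{\theta M_t}$. Fix $\varepsilon>0$ and take $L$ large. By (i) at exponents close to $\theta$, the tilted probability that $|L^3(M_t/t-v_L)-u|\le\varepsilon$ tends to $1$ as $t\to\infty$. The untilted probability of this event is therefore at least $\exp[-tL^{-3}(I(u)+2\varepsilon)]$ for large $t$. This gives (ii) for the signed deviations $u>u_*=\Psi'(-\gamma)$.

Let now $u\le u_*$, and choose $u'$ slightly larger than $u_*$. From any configuration, there is a positive probability that exactly one particle is alive at time $1$. Ask this particle not to branch during a time $\alpha t$, and to have mean velocity at most $-2\gamma$. The probability of this is $\exp[-(1+\gamma^2)\alpha t+o(t)]$. During the remaining time, ask for a velocity at most $v_L+u'L^{-3}$.

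The overall velocity is at most $v_L+uL^{-3}$ if we take $\alpha L^3$ slightly larger than $(u'-u)/(2+2\gamma)$. Since $(1+\gamma^2)/(2+2\gamma)=\gamma$, the cost in units of $t/L^3$ is arbitrarily close to
\[
I(u_*)+\gamma(u_*-u)=I(u).
\]
This completes (ii). For (iii), use the same strategy with $\alpha$ slightly larger than $(2-v)/(2+2\gamma)<1$, followed by a typical evolution. \qed

\subsection{The fluctuations}

We return to the moving frame. Let $L^{5/2}\le t'<t$ with $t-t'=uL^3$, and put $\widehat X=\overline X-\ln(2L^2/\pi^2)$. By Lemma \ref{L3} with $\theta=0$, at any given time one has $g\le h^{3/2}$ with probability tending to $1$. Section \ref{S4} can therefore be applied from any given time origin.

Take first the origins $t'-t_*$ and $t-t_*$. Lemma \ref{L7} gives, in probability,
\begin{equation}\label{end1}
F_\theta(\xi_{t'})=\Gamma(1-\theta)\,e^{\theta\widehat X_{t'}}(1+o(1)),\qquad G^{\widehat X_t+a}(\xi_t)\to\exp(-e^{-a}).
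\end{equation}

Next choose $s'\in[0,s)$ such that $t-t'-t_*-s'$ is a multiple of $s$. Lemma \ref{L5}, with origin $t'-L^2$, gives in probability
\[
\E[F_\theta(\xi_{t'+t_*+s'})\,|\,\F_{t'}]=F_\theta(\xi_{t'})(1+o(1)).
\]
From time $t'+t_*+s'$ on, iterate \eqref{rec} conditionally on $\F_{t'}$, and use \eqref{cancel}. With $d=(v_L-2\lambda)(t-t')$, we obtain in probability
\[
\E\big[e^{\theta(M^*_t-\widehat X_{t'}-d)}\,\big|\,\F_{t'}\big]\longrightarrow\Gamma(1-\theta)\,e^{u\Psi(\theta)}\qquad(-\gamma<\theta<1).
\]

The conditional law of $M_t^*-\widehat X_{t'}-d$ thus converges, in probability, to that of $\mathcal L_u$ plus an independent Gumbel variable. By \eqref{end1}, given $\F_t$, the variable $M^*_t-\widehat X_t$ is asymptotically Gumbel. The characteristic function $\Gamma(1-ik)$ of the Gumbel law has no real zero, so we may divide by it. Hence the law of $\widehat X_t-\widehat X_{t'}-d$, given $\F_{t'}$, converges in probability to that of $\mathcal L_u$. Applying this to successive increments proves the convergence in Theorem \ref{T3}.

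The L\'evy measure is identified from $\int_0^\infty y^ne^y(e^y-1)^{-2}dy=n!\,\zeta(n)$, valid for $n\ge2$. \qed

\section{Conclusion}

The $L$-BBM obeys the predictions \eqref{pred} for the velocity and for the generating function of the position, with $\ln N$ replaced by $L$. In the velocity, at order $L^{-3}$, the rapid motion of the barrier only affects the constant $\kappa$. This constant is characterised through the critical wave and the Poisson system \eqref{kappa1}, but we have no closed formula for it.

The predicted generating function holds for $-\gamma<\theta<1$, and this interval cannot be enlarged. At $\theta=1$ the function $\Psi$ diverges. For $\theta<-\gamma$, the one-particle state alone gives a growth rate $\theta^2-1$, which exceeds $2\theta$. It was suggested in \cite{DS} that the negative deviations of models with selection might depend strongly on the initial number of particles. Theorem \ref{T2} shows that for the $L$-BBM, in the range that it covers, they do not.

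Several questions are not treated here. When $t\to\infty$ is taken first, we control the generating function at real $\theta$, which does not give the convergence of each cumulant separately. We have not studied the crossover near $\theta=1$, which should connect Theorem \ref{T2} with the regime $v>2$ of \cite{DS}. Finally, in view of \cite{BBS}, one expects a Bolthausen--Sznitman genealogy on the time scale $L^3$. A version of Proposition \ref{P} with several types of particles would be a natural route to it.

\end{document}
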